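\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Mp}{{\rm Mp}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Bun}{{\rm Bun}}
\newcommand{\JL}{{\rm JL}}
\newcommand{\Sh}{{\rm Sh}}
\newcommand{\rec}{{\rm rec}}
\newcommand{\BC}{{\rm BC}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
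\newcommand{\cA}{\mathcal{A}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\tpi}{\tilde{\pi}}

\begin{document}

\title{\Large\textbf{On the cuspidal representations of metaplectic covers of
$\GL_2(F)$ and $\SL_2(F)$ in the cohomology of Lubin-Tate spaces of higher order}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The cohomology of the Lubin-Tate curves realizes the local Jacquet-Langlands
and Langlands correspondences for cuspidal representations of $\GL_2(F)$.
We extend this statement to $r$-fold metaplectic covers, for cuspidal
representations of arbitrary level. The curves are replaced by an
$r$-dimensional space $\cM_r$ carrying a local system of rank one, and $r=1$
gives back the Lubin-Tate tower. For $r=2$ and ${\rm char}\,F\neq 2$, dyadic
fields included, the cohomology realizes Waldspurger's involution and the
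Langlands parameter of the Shimura lift. For an odd prime power
$r=\ell^k$ dividing $q-1$, the $\ell$-adic cohomology realizes the metaplectic
Jacquet-Langlands correspondence and the Langlands parameter of Flicker's lift.
\end{abstract}

\section{Introduction}
Let $F$ be a non-archimedean local field whose residue field $\mathbb{F}_q$ has
characteristic $p$. Let $\varpi$ be a uniformizer, $D$ the quaternion division
algebra over $F$, and $\ell\neq p$ a prime. For $p\neq 2$, Ito, Mieda and
Tsushima \cite{IMT} find the curves $X^q+X=Y^{q+1}$ and $a^q-a=s^2$ in the
stable reduction of the Lubin-Tate curve $\mathcal{X}(\varpi^2)$. They show that
the cohomology of these curves attaches to a cuspidal representation $\pi$ of
$\GL_2(F)$ of level $1$ or $1/2$ its Jacquet-Langlands transfer $\JL(\pi)$ and
its Langlands parameter $\rec(\pi)$.

For the whole tower and every level, this realization is the theorem of Deligne
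and Carayol \cite{Ca}. In every height it is due to Boyer \cite{Bo} and
Harris-Taylor \cite{HT}. Weinstein \cite{We} determines the curves which carry
the cohomology at every level for odd $p$, and Imai-Tsushima \cite{IT1} treat
level three for all $p$. For explicit varieties in higher dimension, see
\cite{BW}, \cite{IT2}, \cite{On} and \cite{Ta}. For local shtuka spaces of
reductive groups, see \cite{FS} and \cite{HKW}. In all of these works the group
is linear. We know of no earlier computation of this kind for a non-linear
covering group.

In this paper we extend the realization to covers of degree $r$. At infinite
level, a point of the Lubin-Tate curve is an injection $\cO^2\to\cO(1/2)$ of
bundles on the Fargues-Fontaine curve. We consider the space $\cM_r$ of
injections of $\cO^2$ into a semistable bundle of rank $2$ whose cokernel is
\emph{cyclic of length $r$} and supported at one point. We call it the
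Lubin-Tate space of order $r$. We construct a local system $\cK$ of rank one on
$\cM_r$ which is equivariant under the $r$-fold metaplectic cover. A genuine
cuspidal representation $\tpi$ then has cohomology groups $H^i(\tpi)$, defined
in subsection \ref{coh}. Our main result, Theorem \ref{main}, says that
$H^i(\tpi)=0$ for $i\neq r$ and
\begin{equation}\label{formula}
H^r(\tpi)\simeq \JL(\tpi)\boxtimes\rec(\Sh(\tpi))(-r/2),
\end{equation}
where $\Sh(\tpi)$ is the Shimura lift of $\tpi$ to $\GL_2(F)$. We prove this in
the following two cases.
\begin{itemize}
\item $r=2$ and ${\rm char}\,F\neq2$, with $p$ and $\ell$ arbitrary. The group is
$\Mp_2(F)$, and $\tpi$ is any genuine cuspidal representation whose Shimura lift
is cuspidal. Here $\JL(\tpi)$ is the other member of the Waldspurger packet of
$\tpi$.
\item $r=\ell^k$ is odd and divides $q-1$, with $p$ arbitrary. The group is an
$r$-fold cover of $\GL_2(F)$, and $\tpi$ is any genuine cuspidal representation
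with integral central character. Here $\JL(\tpi)$ is a representation of
$D^\times$.
\end{itemize}
The realization in \cite{IMT} is the case $r=1$, level $1$ or $1/2$, of
\eqref{formula}. Our proofs take the case $r=1$ as an input, so they are not
independent of the theorem of Deligne and Carayol. One expects \eqref{formula}
for every $r$ with $\mu_r\subset F$ and every $\ell\neq p$. We do not prove it
outside the two cases above.

In section \ref{even}, we construct $\cK$ for $r=2$ from intertwining operators
between Heisenberg representations. With coefficients in the Weil representation
of $\Mp_2\times\SO_3$, the cohomology of $\cM_2$ and that of the Lubin-Tate curve
become, up to boundary terms, integrals over two small modifications of one
three-dimensional cone. This is a geometric form of the commutation of theta
lifting with Hecke operators, which goes back to Eichler and Rallis. For
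algebraic curves, geometric Weil representations and this commutation are due to
Lafforgue and Lysenko; see \cite{LL} and \cite{Ly}.

In section \ref{odd}, we construct $\cK$ for odd $r$ from the second Chern class,
following the construction of central extensions by Deligne \cite{De}. See also
\cite{Zh}. Modulo $\ell$ the twist disappears, and the cohomology of $\cM_r$
computes the $r$-th Adams operation on the Langlands parameter. The choice of
$\cM_r$ is suggested by the twisted Satake equivalence of Finkelberg-Lysenko
\cite{FL}. The congruence is an analogue of the fact that Lusztig's quantum
Frobenius reduces to the usual Frobenius. Congruences of a related kind are used
for functoriality in \cite{TV}. In section \ref{ana}, we compute $H^i(\tpi)$ in
both cases.

\begin{notation}
Let $L$ be a sufficiently large finite extension of
$W(\overline{\mathbb{F}}_\ell)[1/\ell]$, containing $\mu_8$ and a chosen
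$\sqrt{q}$. Let $O$ be its ring of integers, with maximal ideal $\lambda$.
Representations have coefficients in $L$, and a bar denotes the reduction modulo
$\lambda$ of a stable lattice. Cuspidal representations are irreducible. We
write $\Theta_\pi$ for the character of $\pi$. Characters of $F^\times$ are viewed
as characters of the Weil group $W_F$, with geometric Frobenius elements
corresponding to uniformizers. The twist $(s)$ is the twist by the character
$|\cdot|^s$ of $W_F$, and $\rec$ is the unitarily normalized correspondence.

We use the categories of \'etale sheaves of \cite{Sch} with coefficients in
$\Lambda=O/\ell^m$. An $O$-sheaf is a compatible system of these. A map of
$O$-sheaves is an \emph{isogeny} if its cone is killed by a power of $\ell$. For
a family of spaces over a base, $R\Gamma_c$ means the relative cohomology. We
write $\BC(E)$ for the space of global sections of a bundle $E$ on the
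Fargues-Fontaine curve.
\end{notation}

\section{Preliminaries from \cite{FS} and \cite{Ca}}
In this section we define the spaces $\cM_r$ and their cohomology, and we state
what is known for $r=1$.

\subsection{Lubin-Tate spaces of order $r$}
We work with perfectoid spaces over $\overline{\mathbb{F}}_q$. Let $X={\rm Div}^1$
be the space of divisors $y$ of degree one on the Fargues-Fontaine curve. It is
proper and cohomologically smooth of dimension one. The geometric stalk of a
sheaf on $X$ carries an action of $W_F$. This identifies local systems on $X$ with
representations of $W_F$, compatibly with cohomology \cite[II.1, IV.7]{FS}. When
we need to fix a point of $X$, we extend the base to an algebraically closed
perfectoid field. This extension is fully faithful on sheaves
\cite[Theorem 19.5]{Sch}.

Let $B^+$ be the completed local ring of the curve along $y$, let $t$ be a local
equation of $y$, and put $B=B^+[1/t]$. Let $B_e$ be the ring of functions with
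poles only at $y$. We have an exact sequence of sheaves over $X$
\begin{equation}\label{fund}
0\to F\to B_e\to B/B^+\to0 .
\end{equation}
We fix a non-trivial character $\psi:F\to O^\times$. By \eqref{fund} it defines a
multiplicative local system $\cL_\psi$ on $B/B^+$. Its restriction to the affine
line $t^{-1}B^+/B^+$ is the sheaf of Ramero \cite{Ra}. The group $F$ acts
trivially on the cohomology of the connected group $\BC(\cO(y))$, so
\begin{equation}\label{van}
R\Gamma_c(t^{-1}B^+/B^+,\cL_\psi)=0 .
\end{equation}

\begin{definition}
For odd $r$ we put $E_r=\cO(r/2)$, $G=\GL_2(F)$ and $G'=D^\times$. For $r=2$ we
put $E_2=\cO(y)^2$ and $G=G'=\SL_2(F)$. Let $\cM_r\to X$ be the space of
injections $\cO^2\to E_r$ whose cokernel is locally isomorphic to $B^+/t^r$. For
$r=2$ we also require the determinant to be $1$.
\end{definition}

The group $G$ acts on the source and $G'$ acts on the target. Let $\Gr_r\to X$ be
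the space of subsheaves of $E_r$ with such a cokernel. It is an iterated
$\bA^1$-torsor over a $\bP^1$-bundle, of relative dimension $r$. The map
$\cM_r\to\Gr_r$ is a $G$-torsor over the open subspace $\Gr_r^a$ where the
subsheaf is semistable. The space $\cM_1$ is the Lubin-Tate tower at infinite
level, and $\cM_1\to\Gr_1$ is the period map of Gross and Hopkins.

\subsection{Cohomology attached to a genuine representation}\label{coh}
Let $\tilde{G}$ and $\tilde{G}'$ be central extensions of $G$ and $G'$ by $\mu_r$.
We fix a faithful character $\chi:\mu_r\to O^\times$. A representation is
\emph{genuine} if $\mu_r$ acts by $\chi$. Let $\cK$ be a
$\tilde{G}\times\tilde{G}'$-equivariant $O$-local system of rank one on $\cM_r$,
on which $\mu_r\times\mu_r$ acts by $\chi^{-1}\boxtimes\chi$.

Let $\tpi$ be a genuine cuspidal representation of $\tilde{G}$ with integral
central character, and let $\tpi^\circ$ be a stable lattice. Then
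$\cK\otimes\tpi^\circ$ descends to $\Gr_r^a$. Taking the geometric fiber over $X$,
we set
\[
H^i(\tpi)=\varinjlim_K\Bigl(\varprojlim_m
H^i_c(\Gr_r^a,\cK\otimes\tpi^\circ/\ell^m)^K\Bigr)[1/\ell],
\]
where $K$ runs over the open pro-$p$ subgroups of $\tilde{G}'$. This is a
representation of $\tilde{G}'\times W_F$. It does not depend on $\tpi^\circ$,
because any two lattices in a cuspidal representation are commensurable.

\subsection{The case $r=1$}
For the next theorem see \cite{Ca}, \cite{Bo} and \cite{Fa}. The translation into
the present language and the last assertion are in \cite[IX.3, IX.7.4]{FS}.

\begin{theorem}\label{DC}
Let $r=1$, and let $\pi$ be an integral cuspidal representation of $\GL_2(F)$.
\\1.\ We have $H^1(\pi)\simeq\JL(\pi)\boxtimes\rec(\pi)(-1/2)$, and $H^i(\pi)=0$
for $i\neq1$.
\\2.\ Assume that $\pi$ has trivial central character. Then the $\pi$-part and the
$\JL(\pi)$-part of $R\Gamma_c(\cM_1/F^\times,L)$ are both equal to
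$\pi\boxtimes\JL(\pi)\boxtimes\rec(\pi)(-1/2)[-1]$.
\\3.\ If we take the invariants of $R\Gamma_c(\cM_1/F^\times,O)$ under an open
pro-$p$ subgroup of one of the two groups, we obtain a compact object of the
derived category of smooth $O$-representations of the other.
\end{theorem}

We also need a version modulo $\ell$. Let $\Bun$ be the stack of bundles of rank
$2$. Its semistable stratum of degree $d$ is the classifying stack of $\GL_2(F)$
or of $D^\times$, according as $d$ is even or odd. For a representation $\tau$ of
this group, let $[\tau]_d$ be the extension by zero of the associated sheaf. For
an algebraic representation $V$ of $\GL_2$, let $T_V$ be the Hecke operator of
\cite[IX.2]{FS}, from sheaves on $\Bun$ to sheaves on $\Bun\times X$. We normalize
it so that $T_{\rm std}$ integrates over subsheaves of colength one.

\begin{proposition}\label{modl}
Assume that $\ell$ is odd and divides $q-1$. Let $\pi$ be an integral cuspidal
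representation of $\GL_2(F)$, and put $\rho=\JL(\pi)$ and $\sigma=\rec(\pi)$.
\\1.\ The reductions $\bar\pi$, $\bar\rho$ and $\bar\sigma$ are irreducible. Every
lift of $\bar\sigma$ is $\sigma\otimes\mu$ for a character $\mu\equiv1$ modulo
$\lambda$.
\\2.\ Put $\cF^d=[\bar\pi]_d$ for even $d$ and $\cF^d=[\bar\rho]_d$ for odd $d$. If
$V$ is a representation of $\GL_2$ over $\overline{\mathbb{F}}_\ell$ which is
homogeneous of degree $e$, then
$T_V\cF^d\simeq\cF^{d+e}\boxtimes V(\bar\sigma)$.
\end{proposition}
\begin{proof}
We prove assertion 1. For $\bar\pi$ see \cite[III.1.1]{Vi}. The group
$D^\times/F^\times$ has pro-order prime to $\ell$, and so has $F_1^\times/F^\times$
for every quadratic extension $F_1/F$. Hence $\bar\rho$ is irreducible, and so is
$\bar\sigma$ if $\sigma$ is induced from a character. Otherwise $\sigma$ is
irreducible on the wild inertia group. The cyclotomic character is trivial
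modulo $\ell$, so Tate duality and the Euler characteristic formula give
$H^1(W_F,{\rm ad}^0\bar\sigma)=0$. Thus a lift is determined by its determinant.
A character congruent to $1$ has a square root congruent to $1$, and assertion 1
follows.

For assertion 2 we use the action of perfect complexes on the stack of
$L$-parameters \cite[Chapter X]{FS}. The parameter of $\bar\pi$ is $\bar\sigma$, by
\cite[IX.7.4]{FS} and reduction. Near this irreducible parameter the stack is a
$\mathbb{G}_m$-gerbe over its coarse space. The functions on the coarse space act
on $\cF^0$ by their values at $\bar\sigma$, and $\cF^0$ has no negative
self-extensions. Hence the action on $\cF^0$ factors through the fiber
$B\mathbb{G}_m$ at $\bar\sigma$. This gives the formula, with $\cF^d$ defined as the
translate of $\cF^0$ by the character of weight $d$. The sheaf $\cF^1$ is supported
on the semistable stratum, because its parameter is irreducible \cite[X.2]{FS}.
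It is $[\bar\rho]_1$ by the integral form of Theorem \ref{DC}.1 in \cite{Dat}.
Taking $V=\det^{\pm1}$ identifies the other $\cF^d$.
\end{proof}

\section{The local system on $\cM_2$}\label{even}
In this section we assume ${\rm char}\,F\neq2$. First, we attach an integral
transform to a modification of symplectic bundles. Secondly, we use it to define
$\cK$. Thirdly, we compare the cohomology of $\Gr_2$ with that of the period line
of the Lubin-Tate curve.

\subsection{Transforms of Heisenberg representations}
For a symplectic module $N$ over an $F$-algebra $R$, let $H(N)=N\times R$ be the
group with law
\[
(u,z)(u',z')=(u+u',\,z+z'+\tfrac12\langle u,u'\rangle).
\]
Let $\bW$ be a symplectic $F$-space, and let $\omega$ be the Schr\"odinger
representation of $H(\bW)$ over $\Lambda$ with central character $\psi$. By the
theorem of Stone and von Neumann, $\omega$ is a finitely generated projective
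generator of the smooth representations with this central character, and its
endomorphism ring is $\Lambda$. It extends to the Weil representation of the
metaplectic group.

Put $N=\bW\otimes B^+$. By \eqref{fund} we have
\[
Y:=H(N)\backslash H(\bW\otimes B)=H(\bW)\backslash H(\bW\otimes B_e).
\]
Hence $\omega$ defines a sheaf $\Omega$ on $Y$, equivariant under right
translation by $H(\bW\otimes B_e)$. Translation by a central element $z\in B$
multiplies $\Omega$ by $\cL_\psi(z)$.

Let $N'$ be a family of self-dual lattices with $tN\subset N'\subset t^{-1}N$, such
that $U'=N'/(N\cap N')$ has constant dimension $d$. We identify $U'$ with the
$H(N')$-orbit of the base point of $Y$, and we set
\[
I_{N'}(\omega)=R\Gamma_c(U',\Omega)[d](d/2).
\]
Suppose that the modification of $\bW\otimes\cO$ by $N'$ is identified with
$\bW'\otimes\cO$ for a symplectic $F$-space $\bW'$. Then
$H(\bW')=H(N')\cap H(\bW\otimes B_e)$ acts on $I_{N'}(\omega)$, with central
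character $\psi$.

By the K\"unneth formula, this construction takes orthogonal sums to tensor
products. The same definition applies to a modification at two distinct points.
Integrating in either order shows that the transforms at the two points commute.

\begin{lemma}\label{pol}
Assume that $\bW=A\oplus A^*$ and $N'=P'\oplus P'^\vee$ for a lattice
$P'\subset A\otimes B$. Let $\cA'$ be the modification of $A\otimes\cO$ by $P'$,
and let $e$ be its degree. Then
\[
I_{N'}(C_c^\infty(A))\simeq R\Gamma_c(\BC(\cA'),\Lambda)[e](e/2),
\]
functorially in $(A,P')$. If $\cA'=A'\otimes\cO$, this is the Schr\"odinger
representation $C_c^\infty(A')$ of $H(\bW')$.
\end{lemma}
\begin{proof}
Put $P=A\otimes B^+$ and $\cA=A\otimes\cO$. The representation $C_c^\infty(A)$ is
compactly induced from the character $\psi$ of $A^*\times F$. Hence
$R\Gamma_c(U',\Omega)$ is the cohomology of a sheaf of rank one on the inverse image
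of $U'$ in $(A^*\times F)\backslash H(\bW\otimes B_e)$. This inverse image is the
space of pairs
\[
s\in\BC(\cA+\cA'),\qquad \xi\in P'^\vee/(P+P')^\vee .
\]
Write $s=a+a'$ with $a\in P$ and $a'\in P'$. The corresponding point of $Y$ is
represented by $(a,0)(\xi,0)(a',0)$. Moving $\xi$ to the left produces the central
element $\langle a,\xi\rangle$, which equals $\langle s,\xi\rangle$ modulo $B^+$. So
the sheaf is $\cL_\psi(\langle s,\xi\rangle)$. By \eqref{van}, its integral over
$\xi$ is the constant sheaf on $\BC(\cA')$, with shift $[-2f]$ and twist $(-f)$,
where $f=\dim(P+P')/P'$. We have $d-2f=e$. In the last case, $A'$ acts by
translation of $s$, and $A'^*$ acts through $\psi$ and the pairing with $s$.
\end{proof}

\subsection{Definition of $\cK$}
Let $W=F^2$ with its standard symplectic form, and put $N_W=W\otimes B^+$. We view
$\Gr_2$ as the space of lattices
\begin{equation}\label{lat}
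B^+t^{-1}\tilde{w}+tN_W ,
\end{equation}
where $\tilde{w}\in N_W$ has non-zero reduction $w$ modulo $t$. The lattice depends
only on the line spanned by $\tilde{w}$ modulo $t^2$. The associated bundle is a
subsheaf of $\cO(y)^2$ of degree $0$. It is unstable exactly when it contains a
line bundle of degree $1$, that is, when $\tilde{w}$ can be chosen in $W$. Hence
\begin{equation}\label{bdry}
\Gr_2\setminus\Gr_2^a=\bP^1(F)\times X .
\end{equation}
Removing a profinite set does not change $H^4_c$, so the geometric fibers of
$\Gr^a_2$ are connected. Over $\cM_2$, the modified bundle is identified with
$W'\otimes\cO$ for a second copy $W'$ of $W$. Let $\omega'$ be the Schr\"odinger
representation of $H(W')$.

\begin{lemma}\label{rank1}
On $\cM_2$ we have $I_{N'}(\omega)\simeq\omega'\otimes\cK_\psi$ for a local system
$\cK_\psi$ of rank one. It is equivariant under $\Mp_2(F)\times\Mp_2(F)$, and
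genuine for both factors.
\end{lemma}
\begin{proof}
By the theorem of Stone and von Neumann, $I_{N'}(\omega)=\omega'\otimes\cK_\psi$ for
a complex $\cK_\psi$. In the same way, the transform in the opposite direction is
$I_N(\omega')=\omega\otimes\cK'$. Put $U=N/(N\cap N')$. The composite of the two
transforms is the cohomology, with shift $[2]$ and twist $(1)$, of the pull-back of
$\Omega$ by
\[
U'\times U\to Y;\qquad
(u',u)\mapsto(u',0)(u,0)=(u,0)(u',0)(0,\langle u',u\rangle).
\]
This pull-back is $\Omega|_{U'}\otimes\cL_\psi(\langle u',u\rangle)$. The pairing
between $U'$ and $U$ is perfect. By \eqref{van}, the integral over $u$ is supported
at $u'=0$, and the composite is $\omega$. Hence $\cK_\psi\otimes\cK'\simeq\Lambda$,
and both factors are locally shifts of local systems of rank one.

The sheaf $\Omega$ is constant on a pro-\'etale cover, so it has no non-zero section
with compact support on a line. Thus both factors lie in degrees $\geq0$, and
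therefore in degree $0$. The equivariant structure comes from the Weil
representations on $\omega$ and $\omega'$.
\end{proof}

\begin{definition}
For $r=2$ we put $\tilde{G}=\tilde{G}'=\Mp_2(F)$ and $\cK=\cK_\psi$.
\end{definition}

Let $V$ be a quadratic $F$-space, and let $\omega_V=C_c^\infty(V)$ be the Weil
representation of $\Mp_2(F)\times{\rm O}(V)$ attached to $W\otimes V$. We tensor the
lattices \eqref{lat} with $V$. After diagonalizing $V$, Lemma \ref{rank1} shows that
the transform of $\omega_V$ is $\omega_V\otimes\cK_V$, where $\cK_V$ is an
equivariant local system of rank one on $\cM_2$ with an action of ${\rm O}(V)$.

Let $V^+$ be the sum of $\langle1\rangle$ and a hyperbolic plane. Let $V^-$ be the
anisotropic space of the same dimension and discriminant. Then
$\SO(V^+)=\PGL_2(F)$ and $\SO(V^-)=D^\times/F^\times$. Through the adjoint
representation, $\cM_1/F^\times$ is the space of modifications of $\SO_3$-bundles of
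type $(1,0,-1)$ between $V^+\otimes\cO$ and $V^-\otimes\cO$.

\begin{lemma}\label{KV}
1.\ Over $\cM_1/F^\times$, the transform of $\omega_{V^\pm}$ is the constant sheaf
$\omega_{V^\mp}$, equivariantly under $\Mp_2(F)\times\SO(V^+)\times\SO(V^-)$.
\\2.\ We have $\cK_{V^+}\simeq\cK_{V^-}\simeq\cK$, equivariantly under
$\Mp_2(F)\times\Mp_2(F)$.
\\3.\ The group $\SO(V)$ acts trivially on $\cK_V$.
\end{lemma}
\begin{proof}
For assertion 1, we choose a polarization of $W$ and apply Lemma \ref{pol} with
$A=V^\pm$. We obtain an isomorphism which respects the Heisenberg group and the two
orthogonal groups. The two actions of $\Mp_2(F)$ then differ by a character, and
this group is perfect.

We prove assertion 2. Lemma \ref{pol} with $A=W$ shows that $\cK_V$ is trivial for a
hyperbolic plane $V$. Hence $\cK_{V^+}\simeq\cK$. We fix a geometric point of
$\cM_1/F^\times$, lying over a point $y'$ of $X$. Where $y\neq y'$, the transforms at
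$y$ and $y'$ commute. By assertion 1, this gives an equivariant trivialization of
$\cK_{V^-}\otimes\cK_{V^+}^{-1}$ away from the fiber over $y'$. This local system
descends to $\Gr_2^a$, which is cohomologically smooth over $X$. By purity, the
trivialization and its inverse extend uniquely across the fiber.

We prove assertion 3. By connectedness, the reflection in a vector $v$ with
$(v,v)=a\neq0$ acts on $\cK_V$ by a constant $\epsilon_a$ with $\epsilon_a^2=1$. It is
the constant by which $-1$ acts on $\cK_{\langle a\rangle}$. Take $g\in\GL_2(F)$ of
determinant $a$. It acts on $\cM_2$ by conjugation and on the Heisenberg groups by
$(u,z)\mapsto(gu,az)$. This identifies the constructions of $\cK_{\langle a\rangle}$
and $\cK_{\langle1\rangle}$, and it commutes with $-1$. Hence
$\epsilon_a=\epsilon_1$. Every element of $\SO(V)$ is a product of an even number of
reflections, so it acts trivially.
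\end{proof}

\subsection{Comparison with the Lubin-Tate curve}
Let $V=V^\pm$ and $\bW=W\otimes V$. Let $Q\to X$ be the conic of isotropic lines in
$V\otimes B^+/t$. A point $[v]\in Q$ defines the self-dual lattice
\[
B^+t^{-1}\tilde{v}+\{x\in V\otimes B^+\mid(x,v)\equiv0\bmod t\},
\]
where $\tilde{v}$ is any isotropic lift of $v$. Tensoring with $W$, we obtain a
family of lattices in $\bW\otimes B$ over $Q$. Tensoring \eqref{lat} with $V$, we
obtain another family over $\Gr_2$. Let $I_Q$ and $I_{\Gr}$ be the transforms of
$\omega_V$ along these two families.

\begin{proposition}\label{flop}
There is an $\Mp_2(F)\times\SO(V)$-equivariant isogeny of $O$-sheaves on $X$
\[
R\Gamma_c(\Gr_2,I_{\Gr})[2](1)\longrightarrow R\Gamma_c(Q,I_Q)[1](1/2).
\]
It is an isomorphism if $\ell\neq2$.
\end{proposition}
\begin{proof}
Let $C\subset t^{-1}N/N$ be the cone of tensors $t^{-1}w\otimes v$ with $(v,v)=0$.
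We consider the spaces
\[
Z_1=\{([v],u)\mid [v]\in Q,\ u\in t^{-1}W\otimes v\},\qquad
Z_2=\{([w],u)\mid u\in C\cap(t^{-1}w\otimes V)\},
\]
where $W$ and $V$ are extended to $B^+/t$. The projections $f_i:Z_i\to C$ are
proper, and they are isomorphisms away from the vertex. Their fibers at the vertex
are $Q$ and $\bP(W)$.

We define $s:C\to Y$ by $s(t^{-1}w\otimes v)=(t^{-1}\tilde{w}\otimes\tilde{v},0)$,
where $\tilde{w}$ is any lift and $\tilde{v}$ is an isotropic lift. A change of lifts
adds an element of $N$ whose pairing with $t^{-1}\tilde{w}\otimes\tilde{v}$ lies in
$B^+$. Hence the formula defines a map on $Z_1$ which is constant on the fibers of
the $v$-cover $f_1$, and $s$ is well defined. The space $Z_1$ is the total space of
the planes $U'$ over $Q$. Therefore
\begin{equation}\label{side1}
R\Gamma_c(Q,I_Q)[1](1/2)=R\Gamma_c(C,s^*\Omega\otimes Rf_{1*}\Lambda)[3](3/2).
\end{equation}

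Over $\Gr_2$, the spaces $U'=t^{-1}w\otimes V$ have dimension $3$. Their total space
is an $\bA^1$-torsor over the space of all pairs $([w],t^{-1}w\otimes v)$. A fiber
consists of the lifts $\tilde{w}+atw'$, where $\langle w,w'\rangle=1$. Replacing
$\tilde{w}$ by this lift multiplies the point
$(t^{-1}\tilde{w}\otimes\tilde{v},0)$ of $Y$ by the central element $a(v,v)/2t$. By
\eqref{van}, the integral of $\Omega$ over $a$ vanishes unless $(v,v)=0$. Over the
locus $(v,v)=0$, which is $Z_2$, the map to $Y$ factors through $s\circ f_2$.
Therefore
\begin{equation}\label{side2}
R\Gamma_c(\Gr_2,I_{\Gr})[2](1)=
R\Gamma_c(C,s^*\Omega\otimes Rf_{2*}\Lambda)[3](3/2).
\end{equation}

Let $f:Z\to C$ be the blow-up of the vertex. It is a line bundle over
$\bP(W)\times Q$. It maps to $Z_2$, and it is the blow-up of the smooth space $Z_1$
along $Q$. Pull-back followed by the trace gives an equivariant map
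\[
Rf_{2*}\Lambda\to Rf_*\Lambda\to Rf_{1*}\Lambda ,
\]
which is the identity away from the vertex. At the vertex it is a map
$H^*(\bP(W))\to H^*(Q)$ sending $1$ to $1$. Let $h_W$ and $h_Q$ be the classes of
points of $\bP(W)$ and $Q$. The trace kills the class of the exceptional divisor,
whose restriction to $\bP(W)\times Q$ is $-h_W-2h_Q$. So $h_W$ is sent to $-2h_Q$.
The assertion now follows from \eqref{side1} and \eqref{side2}.
\end{proof}

\section{The local system on $\cM_r$ for odd $r$}\label{odd}
In this section we assume that $r=\ell^k>1$ is odd and divides $q-1$. We construct
the cover $\tilde{G}$ and the local system $\cK$, classify the genuine cuspidal
representations, and study a twisted Hecke operator modulo $\lambda$. We fix an
isomorphism $\mu_r(F)\simeq\mathbb{Z}/r$.

\subsection{The metaplectic gerbe}\label{gerbe}
Let $E$ be a family of bundles over a base $S$. Its fibers at the points of $X$ form
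a vector bundle on $S\times X$, which has Chern classes
$c_i(E)\in H^{2i}(S\times X,\mathbb{Z}/r)$. The class $c_1(\cO(1))$ generates
$H^2(X,\mathbb{Z}/r)={\rm Br}(F)[r]$. Indeed, ${\rm End}(\cO(1/r))$ is the base change
of a division algebra of index $r$, and the class of this $\PGL_r$-bundle is
$\pm c_1(\det\cO(1/r))$. We put
\[
\kappa=\int_Xc_2({\rm End}\,E)=\int_X\bigl(4c_2(E)-c_1(E)^2\bigr)
\in H^2(\Bun_{\PGL_2},\mathbb{Z}/r),
\]
and we choose a $\mu_r$-gerbe $\mathcal{G}$ on $\Bun_{\PGL_2}$ of class $\kappa$.

On the classifying stack of $D^\times/F^\times$ the gerbe has a trivialization, unique
up to isomorphism, because this group has pro-order prime to $\ell$. We put
$\tilde{G}'=D^\times\times\mu_r$ and identify its genuine representations with
representations of $D^\times$. On the classifying stack of $\PGL_2(F)$, the gerbe
defines a central extension by $\mu_r$. Let $\tilde{G}$ be its pull-back to
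$\GL_2(F)$. The center $F^\times$ is a central subgroup of $\tilde{G}$.

\begin{lemma}
Up to an automorphism of $\mu_r$, the restriction of $\tilde{G}$ to $\SL_2(F)$ is the
$r$-fold metaplectic cover.
\end{lemma}
\begin{proof}
On the classifying stack of the diagonal torus $F^\times$ we have
$E=\cL\oplus\cL^{-1}$, so $\kappa=-4\int_Xc_1(\cL)^2$. The component of $c_1(\cL)$ in
$H^2(X)$ is zero, and its component in
$H^1(F^\times)\otimes H^1(X)={\rm Hom}(F^\times,H^1(W_F,\mu_r))$ is the Kummer map.
Hence the commutator pairing on the torus is the power $\pm8$ of the Hilbert symbol,
which has order $r$. By \cite{Mo}, the group $H^2(\SL_2(F),\mu_r)$ is cyclic of order
$r$ and generated by the metaplectic cover. The assertion follows.
\end{proof}

Let $\cH_m$ be the stack of inclusions $E_0\subset E$ of bundles of rank $2$ with
cyclic cokernel of length $m$ at a point $y$. Let $p_1$ and $p_2$ be the maps to
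$\Bun$ given by $E_0$ and $E$. A geometric fiber of $\cH_m$ over $(E,y)$ is an
iterated $\bA^1$-torsor over $\bP^1$, so its $H^2$ is $\mathbb{Z}/r$.

\begin{lemma}\label{chern}
The class $p_2^*\kappa-p_1^*\kappa$ vanishes on $\cH_r$. On a geometric fiber of
$\cH_m$, it is $m$ times a generator of $H^2$.
\end{lemma}
\begin{proof}
First let $m=1$. Put $R=E/E_0$ and $R'=\ker(E|_y\to R)$. Let
$i:\cH_1\to\cH_1\times X$ be the graph of $y$. Over $\cH_1\times X$ we take the bundle
of quotient lines of the fiber of $E$, with tautological line bundle $\mathcal{T}$,
and we put $h=c_1(\mathcal{T})$. The map $E_0\to\mathcal{T}$ vanishes exactly on the
section over the graph given by $R$. By purity, its Euler class is a multiple $u$ of
the class of that section. Since $h^2-c_1(E)h+c_2(E)=0$, this says
\[
(c_1(E)-c_1(E_0))h-(c_2(E)-c_2(E_0))=u\,i_*(h-c_1(R')).
\]
Comparing coefficients, we obtain
\[
c_1(E)-c_1(E_0)=u\,i_*1,\qquad c_2(E)-c_2(E_0)=u\,i_*c_1(R').
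\]
In particular $u=\int_Xc_1(\cO(1))$ is a unit. Put $x=c_1(R')-c_1(R)$ and
$b=c_1(\cO(y)|_y)$. The two equalities give
$p_2^*\kappa-p_1^*\kappa=u(2x+b)$.

A point of $\cH_m$ factors uniquely as $E_0\subset E_1\subset\dots\subset E_m$ with
steps of length one. Let $x_j$ be the class $x$ of the $j$-th step. Multiplication by
$t$ gives $E_j/E_{j-1}\simeq(E_{j-1}/E_{j-2})(y)$, and we have
$\det E_j=(\det E_{j-1})(y)$. Hence $x_j=x_{j-1}-b$. Summing over $j$, we obtain
\[
p_2^*\kappa-p_1^*\kappa=u(2mx_m+m^2b).
\]
This vanishes for $m=r$. On a fiber, $b=0$ and $x_m$ has degree $-2$.
\end{proof}

Let $\cH_r^{\rm ad}$ be the corresponding stack of modifications of $\PGL_2$-bundles,
from even degree to odd degree. The part of $\cH_r$ where $\deg E_0=0$ maps to
$\cH_r^{\rm ad}\times BF^\times$, the second component being $\det E_0$. The fibers
of this map are $(F^\times/F^{\times2})\times B\mu_2(F)$. Since $r$ is odd, pull-back
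is injective on cohomology with coefficients in $\mathbb{Z}/r$. So Lemma \ref{chern}
gives an isomorphism of gerbes
\[
\alpha:p_1^*\mathcal{G}\simeq p_2^*\mathcal{G}\quad\text{on }\cH_r^{\rm ad}.
\]
For modifications from odd degree to even degree, we use the inverse of $\alpha$ for
the reversed modification. In this way we obtain an isomorphism, still written
$\alpha$, on all of $\cH_r$.

\begin{definition}\label{defK}
Both gerbes are trivialized on $\cM_r$, so $\alpha$ defines a
$\tilde{G}\times\tilde{G}'$-equivariant $\mu_r$-torsor on $\cM_r$. Let $\cK$ be the
associated local system of rank one on which $\mu_r\times\mu_r$ acts by
$\chi^{-1}\boxtimes\chi$.
\end{definition}

We are free to multiply $\alpha$ by a $\mu_r$-torsor on $X$. We make this choice in
Proposition \ref{oddprop}, once for all representations.

\subsection{Genuine cuspidal representations}
Let $x\in\GL_2(F)$ be regular elliptic. Its image in $\PGL_2(F)$ generates a compact
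group of pro-order prime to $\ell$, over which the cover splits uniquely. This
defines a lift $s(x)\in\tilde{G}$. For every lift $\tilde{x}$ of $x$ we have
$\tilde{x}^r=s(x^r)$.

We fix a continuous automorphism $\varphi$ of an algebraic closure of $L$ which
induces $a\mapsto a^r$ on the residue field. Since $q\equiv1$ modulo $\ell$, we have
$\sqrt{q}\in\mathbb{Z}_\ell$. Hence $\rec(\pi^\varphi)=\rec(\pi)^\varphi$ by
\cite[Section 35]{BH}.

An integral cuspidal representation $\pi$ of $\GL_2(F)$ is compactly induced from an
irreducible representation $\tau$ of a group $\mathbf{K}$, which is
$F^\times\GL_2(\cO_F)$ or the normalizer of an Iwahori subgroup
\cite[Section 15]{BH}. A Sylow $\ell$-subgroup of $\mathbf{K}/F^\times$ is cyclic, and
an element of $\mathbf{K}$ inverts it. Hence $H^i(\mathbf{K}/F^\times,\mu_r)=0$ for
$i=1,2$, and the cover splits uniquely over $\mathbf{K}/F^\times$. We set
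\[
\pi^\natural={\rm c\text{-}Ind}_{\mathbf{K}\times\mu_r}^{\tilde{G}}
(\tau\boxtimes\chi).
\]
Since $\ell$ is odd, we can write $\pi=\pi_0\otimes\eta\circ\det$, where $\eta\equiv1$
modulo $\lambda$ and the central character of $\pi_0$ has finite order prime to
$\ell$.

\begin{lemma}\label{gen}
1.\ The representation $\pi^\natural$ is irreducible and cuspidal, with reduction
$\bar\pi$. Every genuine cuspidal representation with integral central character is
of this form.
\\2.\ For regular elliptic $x$ we have
\[
\Theta_{\pi^\natural}(s(x))=\Theta_\pi(x),\qquad
\Theta_{\pi^\natural}(\tilde{x}^r)=\Theta_{\pi_0^\varphi\otimes\eta^r\circ\det}(x).
\]
\end{lemma}
\begin{proof}
We have $\chi\equiv1$ modulo $\lambda$. So the induced lattice in $\pi^\natural$ is a
free $O$-module whose reduction is $\bar\pi$, which is admissible and irreducible.
Hence $\pi^\natural$ is admissible and irreducible. It is cuspidal, because it is
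compactly induced.

Conversely, let $\tpi$ be genuine and cuspidal, with integral central character. The
reduction of a lattice has a cuspidal subquotient, and this is $\bar\pi$ for a
cuspidal $\pi$ by \cite[III.5.10]{Vi}. After twisting $\pi$ by a character congruent
to $1$, we may assume that the central characters agree. The dimension of $\tau$ is
divisible by $q-1$. So $\tau$ has $\ell$-defect zero, and its lattice is projective
among representations with the given central character. Since $\bar\tau$ occurs in
the reduction of $\tpi$, it follows that $\tau$ occurs in $\tpi$. Thus
$\tpi\simeq\pi^\natural$.

The value $\Theta_\pi(x)$ is the finite sum of ${\rm tr}\,\tau(gxg^{-1})$ over the
cosets $\mathbf{K}g$ with $gxg^{-1}\in\mathbf{K}$. The same formula holds for
$\pi^\natural$. The conjugates of $s(x)$ which occur lie in the split subgroup, by the
uniqueness of $s$. This gives the first equality. For the second we may assume
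$\pi=\pi_0$. The elements $x$ and $x^r$ generate the same closed subgroup modulo the
center, so the same cosets occur for both. The eigenvalues of $\tau(gxg^{-1})$ are
roots of unity of order prime to $\ell$, and $\varphi$ raises them to the power $r$.
\end{proof}

\subsection{The twisted Hecke operator}
The character $\chi$ turns $\mathcal{G}$ into a $\Lambda^\times$-gerbe, by which we
twist the sheaf of categories of \'etale sheaves on $\Bun$. Twisted sheaves are
locally ordinary sheaves, so the operations for representable maps and universal
local acyclicity make sense for them. A lattice in a genuine representation $\tpi$
gives a twisted $O$-sheaf $[\tpi]_0$. The reduction modulo $\lambda$ of a twisted sheaf
is an ordinary sheaf, because $\chi\equiv1$. Vanishing, local constancy with perfect
stalks, and universal local acyclicity can be tested on this reduction.

Let $\overline{\cH}_r$ be the stack of all inclusions $E_0\subset E$ of colength $r$ at
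one point. It is proper over $\Bun\times X$ for both projections. Let
$j:\cH_r\to\overline{\cH}_r$ be the open stratum. Up to twisting $E_0$ by a line
bundle, the other strata are the $\cH_m$ with $m$ odd and $m<r$.

Through $\alpha$, the constant sheaf on $\cH_r$ is a sheaf twisted by the difference of
$p_2^*\mathcal{G}$ and $p_1^*\mathcal{G}$. Let $\mathcal{S}_!$ be its extension by
zero, with shift $[r]$ and twist $(r/2)$. It is universally locally acyclic over
$\Bun\times X$, since its reduction is \cite[VI.6]{FS}. Let $\mathcal{S}_*$ be the
relative Verdier dual of the corresponding sheaf for $\chi^{-1}$. We put
\[
T\cF=Rp_{2*}(p_1^*\cF\otimes\mathcal{S}_!),\qquad
T_*\cF=Rp_{2*}(p_1^*\cF\otimes\mathcal{S}_*),
\]
where $p_2$ now takes values in $\Bun\times X$. By definition, $H^{i+r}(\tpi)(r/2)$ is
the rational cohomology in degree $i$ of the stalk of $T[\tpi]_0$ at $E_r$.

\begin{lemma}\label{clean}
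The natural map $\mathcal{S}_!\to\mathcal{S}_*$ is an isogeny.
\end{lemma}
\begin{proof}
We restrict the cone to a geometric fiber of a stratum $\cH_m$ with $m<r$. Its
reduction modulo $\lambda$ is bounded, with constant cohomology sheaves
\cite[VI.6]{FS}. So modulo any power of $\ell$, its cohomology sheaves are twisted
local systems which are successive extensions of constant sheaves. They are
representations of the pro-$\ell$ fundamental group of a $\mu_r$-gerbe on the fiber, on
which $\mu_r$ acts through $\chi$.

The fiber has no $H^1$, and the gerbe has class $m$ times a generator by Lemma
\ref{chern}. By the Leray spectral sequence, this pro-$\ell$ group is $\mu_r/\mu_r^m$.
Hence the cohomology sheaves are killed by $\chi(\zeta)^m-1\neq0$, where $\zeta$
generates $\mu_r$. The number of strata and the amplitude are bounded, so the cone is
killed by a power of $\ell$.
\end{proof}

\begin{lemma}\label{adams}
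Let $\cF^d$ be as in Proposition \ref{modl}. Then $T\cF^d$ and $T_*\cF^d$ are finite
successive extensions of shifts of sheaves $\cF^{d+r}\boxtimes\nu$, with $\nu$ a local
system on $X$. The first lies in degrees $\leq0$, and the second lies in degrees
$\geq0$. The Euler characteristic of $T\cF^d$ is
$\cF^{d+r}\boxtimes\overline{\sigma^\varphi}$.
\end{lemma}
\begin{proof}
Modulo $\lambda$, the two kernels come from the local Hecke stack. They lie in relative
perverse degrees $\leq0$ and $\geq0$ respectively. By the geometric Satake equivalence
\cite[Chapter VI]{FS}, their perverse cohomology sheaves correspond to representations
of $\GL_2\times W_F$ of degree $r$. So the first two assertions follow from Proposition
\ref{modl}.2.

Let $t_m$ be the class of the constant sheaf on $\cH_m$, with shift $[m]$ and twist
$(m/2)$, in the Grothendieck ring of the Satake category. Consider the convolution of
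$\cH_1$ with $\cH_m$. Its fiber over the stratum $\cH_{m+1}$ is a point. Its fiber over
the stratum $\cH_{m-1}$ is $\bA^1$ for $m\geq2$ and $\bP^1$ for $m=1$. The twist $(1)$ is
trivial modulo $\ell$. Hence
\[
t_1^2=t_2+2\det,\qquad t_1t_m=t_{m+1}+t_{m-1}\det\quad(m\geq2).
\]
These are the relations satisfied by the power sums in two variables. So $t_r$ is the
$r$-th Adams operation applied to the standard representation. Since $r$ is a power of
$\ell$, its value at $\bar\sigma$ is the twist of $\bar\sigma$ by $a\mapsto a^r$.
\end{proof}

\section{Analysis of the cuspidal part of the cohomology of $\cM_r$}\label{ana}
In this section we compute $H^i(\tpi)$, first for $r=2$ and then for odd $r$. The main
theorem is stated in subsection \ref{con}.

\subsection{Analysis for $r=2$}
We keep the notation of section \ref{even}. Let $\pi^+$ be a cuspidal representation of
$\SO(V^+)=\PGL_2(F)$, and let $\pi^-=\JL(\pi^+)$. Both are self-dual and of dimension
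greater than one. We write the $\pi^\pm$-part of $\omega_{V^\pm}$ as
$\pi^\pm\boxtimes\tpi^\pm$. By \cite[Chapitre 3]{MVW}, the theta lift $\tpi^\pm$ is zero
or a genuine cuspidal representation of $\Mp_2(F)$.

\begin{proposition}\label{evenprop}
We have $H^2(\tpi^\pm)\simeq\tpi^\mp\boxtimes\rec(\pi^+)(-1)$, and $H^i(\tpi^\pm)=0$ for
$i\neq2$.
\end{proposition}
\begin{proof}
Put $V=V^\pm$ and $V'=V^\mp$. We choose open pro-$p$ subgroups $K\subset\Mp_2(F)$ and
$J\subset\SO(V)$ with $(\pi^\pm)^J\neq0$. Let $z$ be an element of the $O$-valued Hecke
algebra of $(\SO(V),J)$ which is a non-zero multiple of the central idempotent of
$\pi^\pm$. It acts on the $K\times J$-invariants of both sides of Proposition
\ref{flop}, and up to isogeny it cuts out a direct summand of each.

First we show that $z$ kills the contributions of the unstable loci. A point of
\eqref{bdry} is given by a rational vector $w$. Lemma \ref{pol} with $A=w\otimes V$
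shows that the stalk of $I_{\Gr}$ there is a shift of the cohomology of
$\BC(V\otimes\cO(y))$. This has rank one, so $\SO(V)$ acts through a character.

Let $Q^a\subset Q$ be the locus where the modified orthogonal bundle is semistable. For
$V=V^-$ it is all of $Q$. For $V=V^+$ its complement is the set of rational isotropic
lines $[v]$. By Lemma \ref{pol}, the stalk of $I_Q$ at such a line is the cohomology of
the extension of $v^\perp/Fv$ by $\BC(\cO(y))$. It is a shift of
$C_c^\infty(v^\perp/Fv)$, on which the unipotent radical of the stabilizer of $[v]$ acts
trivially. So this contribution is parabolically induced. In both cases the
contribution is a shift of a torsion-free representation which is killed by $z$.

The map $\cM_1/F^\times\to Q^a$ is an $\SO(V')$-torsor. By Lemma \ref{KV}, the sheaf
$I_Q|_{Q^a}$ is the one attached to $\omega_{V'}$, and $I_{\Gr}|_{\Gr_2^a}$ is the one
attached to $\cK\otimes\omega_V$. Hence Proposition \ref{flop} gives an isomorphism up
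to isogeny between the $z$-parts of
\begin{equation}\label{two}
R\Gamma_c(\Gr_2^a,\cK\otimes\omega_V^J)^K[2](1)\quad\text{and}\quad
R\Gamma_c(Q^a,\omega_{V'}^K)^J[1](1/2).
\end{equation}
On the left, $z$ acts only on $\omega_V^J$. So the rational cohomology of the $z$-part in
degree $i$ is $(\pi^\pm)^J\otimes H^{i+2}(\tpi^\pm)^K(1)$.

The right side of \eqref{two} is the $\ell$-adic completion of the derived coinvariants
\[
\bigl(R\Gamma_c(\cM_1/F^\times,O)^J\otimes\omega_{V'}^K\bigr)_{\SO(V')}[1](1/2).
\]
By Theorem \ref{DC}.2 and the compactness in Theorem \ref{DC}.3, the $z$-part of the
first factor is isogenous to a lattice in
$(\pi^\pm)^J\otimes\pi^\mp\otimes\rec(\pi^+)(-1/2)[-1]$. The representation $\pi^\mp$ is
compactly induced from a compact open subgroup. So the $z$-part of the coinvariants is
isogenous to a submodule of a free $O$-module, placed in degree $0$, which spans
\[
(\pi^\pm)^J\otimes(\tpi^\mp)^K\otimes\rec(\pi^+).
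\]
This space has finite dimension, so the completion changes nothing. All the maps
commute with $W_F$ and with the Hecke operators of both groups. Letting $K$ shrink, we
obtain the assertion.
\end{proof}

\subsection{Analysis for odd $r$}
We keep the notation of section \ref{odd}.

\begin{proposition}\label{oddprop}
The isomorphism $\alpha$ can be chosen so that, for every integral cuspidal
representation $\pi=\pi_0\otimes\eta\circ\det$, we have
\[
H^r(\pi^\natural)\simeq\JL(\pi)\boxtimes
\bigl(\rec(\pi_0^\varphi)\otimes\eta^r\bigr)(-r/2),
\qquad H^i(\pi^\natural)=0\quad(i\neq r).
\]
\end{proposition}
\begin{proof}
On $\cH_r$ we have $\det E=(\det E_0)(ry)$. So twisting $\pi$ by $\eta\circ\det$ twists
the cohomology by $(\eta\circ{\rm Nrd})\boxtimes\eta^r$, and we may assume $\pi=\pi_0$.
Put $\rho=\JL(\pi)$ and $\sigma_0=\rec(\pi^\varphi)$. If $\omega_\pi$ is the central
character of $\pi$, then $\det\sigma_0=\omega_\pi^r$.

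First we determine the cohomology up to a character. The sheaves $[\pi^\natural]_0$ and
$[\rho]_r$ have reductions $\cF^0$ and $\cF^r$. By Lemma \ref{adams}, their transforms
by $T$ and by $T_*$ are supported on the semistable strata. There, their invariants
under an open pro-$p$ subgroup are locally constant on $X$ with perfect stalks. These
lie in degrees $\leq0$ for $T$, and in degrees $\geq0$ for $T_*$. By Lemma \ref{clean},
$T[\pi^\natural]_0$ and $T[\rho]_r$ are therefore concentrated in degree $0$ up to
isogeny.

In particular $H^i(\pi^\natural)=0$ for $i\neq r$. By Lemma \ref{adams}, the reduction
of $H^r(\pi^\natural)(r/2)$ is $\bar\rho\boxtimes\bar\sigma_0$. The center of $D^\times$
acts by $\omega_\pi$, so $D^\times$ acts through a quotient of pro-order prime to $\ell$.
With Proposition \ref{modl}.1 we obtain, up to isogeny,
\begin{equation}\label{mu}
T[\pi^\natural]_0\simeq[\rho]_r\boxtimes(\sigma_0\otimes\mu)
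\end{equation}
for a character $\mu\equiv1$ of $W_F$. It remains to show that $\mu$ does not depend on
$\pi$ and that $\mu^r=1$.

Secondly we use the commutativity of modifications. We fix a point $y'$ of $X$, and let
$y$ vary in $X^\circ=X\setminus\{y'\}$. We write $T_y$ and $T_{y'}$ for the operator $T$
at these points. On sheaves in degree $0$, both $T_{y'}T_y$ and $T_yT_{y'}$ integrate
over the inclusions $E_0\subset E$ whose cokernel is cyclic of length $r$ at each of $y$
and $y'$. They use two isomorphisms of gerbes on this stack, which differ by a
$\mu_r$-torsor.

We restrict to the locus where $E$ is semistable. Then the torsor is a
$\PGL_2(F)$-equivariant torsor on a bundle over $X^\circ$, whose fiber is a product of
two iterated $\bA^1$-torsors over $\bP^1$. Neither this fiber nor $\PGL_2(F)$ has any
$H^1$ with coefficients in $\mu_r$. So the torsor comes from $X^\circ$. It defines a local
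system $\cN$ of rank one on $X^\circ$, independent of $\pi$, with $\cN^{\otimes r}$ trivial
and
\[
T_{y'}T_y[\pi^\natural]_0\simeq\cN\otimes T_yT_{y'}[\pi^\natural]_0 .
\]
We insert \eqref{mu} on both sides. As $y$ varies, the left side is a multiple of
$\sigma_0\otimes\mu$, and the right side is the sum of two copies of
$\cN\otimes T_y[\rho]_r$. Hence, rationally,
\begin{equation}\label{iso}
T[\rho]_r\ \text{ is a multiple of }\ \sigma_0\otimes\mu\otimes\cN^{-1}\ \text{ on }X^\circ .
\end{equation}

Thirdly we use adjunction. Since $\mathcal{S}_!$ is universally locally acyclic with
proper support, $T$ has a left adjoint $T^L$ relative to $X$. Its kernel is the
transposed Verdier dual of $\mathcal{S}_!$; see \cite[IV.2]{FS}. We defined $\alpha$ on
reversed modifications as the inverse. So by Lemma \ref{clean}, $T^L$ is isogenous to
$T$ followed by the twist of bundles by $\cO(-ry)$. This twist multiplies our sheaves by
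the character $\omega_\pi^{-r}=\det\sigma_0^{-1}$ of $W_F$. By \eqref{mu} and
\eqref{iso}, the sheaf $T^LT[\pi^\natural]_0$ is rationally in degree $0$, and on
$X^\circ$ it is a multiple of
\[
\sigma_0\otimes\sigma_0^\vee\otimes\mu^2\otimes\cN^{-1}.
\]
The counit $T^LT[\pi^\natural]_0\to[\pi^\natural]_0$ is rationally non-zero at every
point of $X$, because $T[\pi^\natural]_0$ is. Therefore $\mu^2\otimes\cN^{-1}$ is a
constituent of ${\rm End}(\sigma_0)$ on $X^\circ$.

By purity, restriction from $X$ to $X^\circ$ is fully faithful on local systems. So
$\mu^2\otimes\cN^{-1}$ is the restriction of a character $\epsilon$ of $W_F$ with
$\sigma_0\otimes\epsilon\simeq\sigma_0$. Then $\epsilon^2=1$ and $\epsilon\equiv1$ modulo
$\lambda$, which forces $\epsilon=1$. Thus $\mu^2\simeq\cN$ on $X^\circ$. Squaring is
bijective on characters congruent to $1$. Hence $\mu$ is independent of $\pi$, and
$\mu^r=1$. We multiply $\alpha$ by the $\mu_r$-torsor on $X$ which cancels $\mu$ in
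\eqref{mu}, and the assertion follows.
\end{proof}

\subsection{Conclusion}\label{con}
We now recall the metaplectic correspondences and state the main theorem.

\paragraph{Double cover:}
Let ${\rm char}\,F\neq2$, and let $\pi$ be a cuspidal representation of $\PGL_2(F)$. Its
Waldspurger packet with respect to $\psi$ consists of the theta lifts $\tpi^+$ of $\pi$
and $\tpi^-$ of $\JL(\pi)$. We put
\[
\Sh(\tpi^\pm)=\pi,\qquad \JL(\tpi^\pm)=\tpi^\mp .
\]
By \cite{Wa}, which is written for ${\rm char}\,F=0$, these lifts are non-zero and
distinct, and they exhaust the genuine cuspidal representations of $\Mp_2(F)$ other than
the odd Weil representations. Our proof does not use this classification.

\paragraph{Cover of odd degree:}
Let $r=\ell^k>1$ be odd and divide $q-1$. Let $\tpi$ be a genuine cuspidal
representation of the cover $\tilde{G}$ of subsection \ref{gerbe}, with integral central
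character. We define a cuspidal representation $\Sh(\tpi)$ of $\GL_2(F)$ and an
irreducible representation $\JL(\tpi)$ of $D^\times$ by
\[
\Theta_{\Sh(\tpi)}(x)=\Theta_{\tpi}(\tilde{x}^r),\qquad
\Theta_{\JL(\tpi)}(x')=-\Theta_{\tpi}(s(x)).
\]
Here $x\in\GL_2(F)$ is regular elliptic, and $x'\in D^\times$ has the same characteristic
polynomial. The first relation is the elliptic part of the character relation of
Flicker \cite{Fl} and Flicker-Kazhdan \cite{FK}. The two representations are unique by
the orthogonality of elliptic characters. They exist by Lemma \ref{gen}: for
$\tpi=\pi^\natural$ they are $\pi_0^\varphi\otimes\eta^r\circ\det$ and $\JL(\pi)$. We take
$\cK$ as in Definition \ref{defK}, with $\alpha$ as in Proposition \ref{oddprop}.

\begin{theorem}\label{main}
Assume one of the following.
\\1.\ We have $r=2$ and ${\rm char}\,F\neq2$, and $\tpi$ belongs to the Waldspurger
packet of a cuspidal representation of $\PGL_2(F)$.
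\\2.\ The integer $r=\ell^k>1$ is odd and divides $q-1$, and $\tpi$ is a genuine cuspidal
representation of $\tilde{G}$ with integral central character.
\\Then the cohomology of $(\cM_r,\cK)$ satisfies $H^i(\tpi)=0$ for $i\neq r$, and
\[
H^r(\tpi)\simeq\JL(\tpi)\boxtimes\rec(\Sh(\tpi))(-r/2)
\]
as a representation of $\tilde{G}'\times W_F$.
\end{theorem}
\begin{proof}
Case 1 is Proposition \ref{evenprop}. Case 2 follows from Lemma \ref{gen} and
Proposition \ref{oddprop}.
\end{proof}

Finally we write out case 2 for induced parameters. For $p\neq2$ this covers every level,
and in particular the genuine representations induced from the types of level $1$ and
$1/2$ studied in \cite{IMT}.

\begin{corollary}
In case 2, let $\tpi=\pi^\natural$ with $\rec(\pi)={\rm Ind}_{F_1/F}\,\xi$, where $F_1/F$ is
a separable quadratic extension and $\xi$ is a character of $F_1^\times$. Then
\[
H^r(\tpi)\simeq\JL(\pi)\boxtimes({\rm Ind}_{F_1/F}\,\xi^r)(-r/2).
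\]
\end{corollary}
\begin{proof}
Both sides behave in the same way under twisting, so we may assume $\pi=\pi_0$. Then
$\xi$ has finite order prime to $\ell$ on $F^\times$. The same holds on $F_1^\times$,
because $F_1^\times/F^\times$ has pro-order prime to $\ell$. Hence $\xi^\varphi=\xi^r$.
\end{proof}

\end{document}
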